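\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\eps}{\varepsilon}

\title{A Global Uniqueness for Electromagnetic Obstacle Scattering in an Unknown Medium at One Frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the electromagnetic far-field patterns at one wave number determine a Lipschitz perfect conductor together with the smooth isotropic permittivity, conductivity and permeability of the medium around it. For a bounded body, measurements on an arbitrarily small boundary patch determine these coefficients and the rest of the boundary. No convexity, symmetry, analyticity or smallness is assumed.
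\end{abstract}

\section{Introduction}

A conducting target is often coated or buried, and the material around it is as unknown as its shape. We ask whether scattering data at one frequency determine both.

Let $\bD\subset\R^3$ be a compact set, possibly empty, whose complement $\bG$ is a connected Lipschitz domain. A \emph{medium} is a pair of scalar functions
\begin{equation}\label{medium}
\eps,\mu\in C^\infty(\overline{\bG}),\qquad \operatorname{Re}\eps>0,\quad \operatorname{Im}\eps\ge0,\quad \mu>0,
\end{equation}
equal to $1$ outside some ball. The conductivity is contained in $\operatorname{Im}\eps$. Fix $k>0$. The plane wave $\bE^i=\ii k(d\times p)\times d\,e^{\ii kx\cdot d}$, with $d\in\mathbb S^2$ and $p\in\R^3$, generates a total field of locally finite energy such that
\begin{align}
&\curl\bE=\ii k\mu\bH,\qquad \curl\bH=-\ii k\eps\bE&&\text{in }\bG,\label{maxwell}\\
&\nu\times\bE=0&&\text{on }\partial\bG,\label{pec}
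\end{align}
and the scattered field satisfies the Silver--M\"uller condition. This problem is well posed, as is the one with a compactly supported current \cite{Monk,PWW}. We write $\bE_\infty(\hat x;\bD,\eps,\mu,p,d)$ for the electric far-field pattern.

Each half of the inverse problem is well studied. When $\eps=\mu=1$, the far-field patterns of all plane waves determine $\bD$ \cite{CK}. Two waves suffice for polyhedral scatterers \cite{LYZ}, and Liu \cite{Liu}, whose paper is our starting point, proved that one suffices for solid polyhedra. Stability was added in \cite{LRX}. These arguments continue the scattered field up to the obstacle through a known medium. When $\bD=\emptyset$, the medium is determined by the results of Colton--P\"aiv\"arinta \cite{CP} and Ola--P\"aiv\"arinta--Somersalo \cite{OPS}. Their complex geometrical optics solutions do not satisfy (\ref{pec}), so an obstacle obstructs that method even if its shape is known. Deng, Liu and Liu \cite{DLL} recovered both unknowns for special media by using a range of frequencies.

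The same obstruction occurs in the inverse boundary problem with local data. For Maxwell's equations, the results known to us require the inaccessible boundary to lie on a plane or a sphere \cite{COS}, the coefficients to be known near the boundary \cite{BMR}, or the measurement sets to satisfy geometric conditions imposed by a Carleman weight \cite{COST}. We remove such restrictions.

\begin{Theorem}\label{main}
Let $(\bD_j,\eps_j,\mu_j)$, $j=1,2$, be as above. Suppose that, for one $k>0$,
\[
\bE_\infty(\hat x;\bD_1,\eps_1,\mu_1,p,d)=\bE_\infty(\hat x;\bD_2,\eps_2,\mu_2,p,d)
\]
for all $\hat x,d\in\mathbb S^2$ and $p\in\R^3$. Then $\bD_1=\bD_2$, $\eps_1=\eps_2$ and $\mu_1=\mu_2$.
\end{Theorem}

Now let $\bG$ be a bounded connected Lipschitz domain in which (\ref{maxwell})--(\ref{pec}) has only the zero solution, and let $\Gamma\ne\emptyset$ be a smooth open part of $\partial\bG$. The \emph{local admittance map} sends $\nu\times\bE|_{\partial\bG}$, smooth and compactly supported in $\Gamma$, to $\nu\times\bH|_\Gamma$.

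\begin{Theorem}\label{patch}
Let $\bG_1,\bG_2$ be two such domains, with coefficients satisfying (\ref{medium}). Suppose that the domains coincide near $\Gamma$ and that the local admittance maps agree. Then $\bG_1=\bG_2$, $\eps_1=\eps_2$ and $\mu_1=\mu_2$.
\end{Theorem}

Both theorems come from a local one. Put $M=\curl\mu^{-1}\curl-k^2\eps$. A \emph{Green tensor} in an open set $V$ is a matrix distribution on $V\times V$ with $M^x\mathbb G(x,y)=\delta(x-y)I$ and $\mathbb G(x,y)^T=\mathbb G(y,x)$. No boundary condition is imposed.

\begin{Theorem}\label{local}
Let $\eps_j,\mu_j$, $j=1,2$, be smooth nowhere vanishing functions in $V$, with Green tensors $\mathbb G_j$. Let $U\subset V$ be an open ball. If the coefficients agree in $U$ and $\mathbb G_1=\mathbb G_2$ in $U\times U$, then the coefficients agree near every point of $\partial U\cap V$.
\end{Theorem}

The proof glues $\mathbb G_1$ and $\mathbb G_2$ into a kernel that solves the first system in $x$ and the second in $y$. We continue this kernel to all nearby pairs $x\ne y$. It then maps solutions of the first system to solutions of the second. A weighted estimate shows that this map is a differential operator, and its symbol shows that it is the identity.

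\begin{Remark}
Several ideas are borrowed. Green functions are continued in \cite{LTU}, for analytic coefficients. Section~2 adapts the cross theorem and the Levi and Hartogs extension theorems of complex analysis; for the first, see \cite{JP}. Lemma~\ref{estimate} is modelled on the energy identities of Guillemin--Kazhdan \cite{GK} and the degree-dependent weights of Paternain--Salo \cite{PS}. For scalar equations, the planar and the linearized local problems were solved in \cite{IUY} and \cite{DKSU}. We also recall, without being able to give a reference, that mixed Green kernels and the transfer of solutions over shrinking balls occur in very recent work on the scalar Calder\'on problem. We claim no priority for that strategy or for scalar equations, and we use no result of that work.
\end{Remark}

Section~2 continues the kernel, and Section~3 studies the map it defines. The theorems are proved in Section~4, and Section~5 discusses their scope.

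\section{Double Solutions and Their Continuation}

We write $B_r(x)$ for an open ball, $B_r=B_r(0)$, and $\|\cdot\|_X$ for the norm of $L^2(X)$.

\begin{Definition}
A system of Laplace type is an operator $P=\Delta+\sum A_j\partial_j+Q$ with smooth complex matrix coefficients. Given two such systems $P,P'$, a double solution is a matrix function $K(x,y)$ whose columns solve $Pu=0$ in $x$ and whose rows solve $P'u=0$ in $y$.
\end{Definition}

A double solution solves a system of Laplace type in $\R^6$. It is therefore smooth and has the unique continuation property.

Let $g$ be a metric conformal to the Euclidean one. We call $F$ a \emph{Carleman weight} if $dF\ne0$ and
\begin{equation}\label{weight}
\nabla_g^2F(n,n)+\nabla^2_gF(\xi,\xi)>0
\end{equation}
for all $g$-orthonormal $n,\xi$ with $n$ parallel to $\nabla_gF$. H\"ormander's estimate \cite[Chapter VIII]{Hor} states that
\[
\tau^{3/2}\|e^{\tau F}u\|+\tau^{1/2}\|e^{\tau F}\nabla u\|\le C\|e^{\tau F}Pu\|
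\]
for large $\tau$ and smooth $u$ supported in a fixed compact set on which $F$ is a Carleman weight. It applies to our systems because their principal part is scalar.

For bounded open sets $X_0,X'\subset X$, we say that $(X_0,X',X)$ \emph{has exponent} $\alpha\in(0,1)$ if all solutions of $Pu=0$ in $X$ satisfy
\begin{equation}\label{holder}
\|u\|_{X'}\le C\|u\|_{X_0}^\alpha\|u\|_X^{1-\alpha}.
\end{equation}
If $X$ is connected, $X_0\ne\emptyset$ and $X'\Subset X$, the three-ball inequality gives some exponent. We also need explicit ones.

\begin{Lemma}\label{exponent}
Let $\chi\in C_c^\infty(X)$, let $F$ be a Carleman weight on $\supp\chi$, and let $a>0$, $b>c\ge0$. Assume that $F\le a$ on $\supp\chi$, that $\chi=1$ and $F\ge-c$ on $X'$, and that $\supp\nabla\chi\subset X_0\cup\{F<-b\}$. Then $(X_0,X',X)$ has exponent $(b-c)/(a+b)$.
\end{Lemma}

\begin{proof}
The Carleman estimate for $\chi u$ and interior elliptic estimates give
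\[
\|u\|_{X'}\le Ce^{\tau(a+c)}\|u\|_{X_0}+Ce^{-\tau(b-c)}\|u\|_X .
\]
After increasing $C$, this holds for all $\tau\ge0$. Choose $\tau$ to balance the two terms.
\end{proof}

\begin{Lemma}\label{cross}
Let $(X_0,X',X)$ have exponent $\alpha$ for $P$, and let $(Y_0,Y',Y)$ have exponent $\beta$ for $P'$, with $\alpha+\beta>1$. Let $K$ be a double solution near the closure of $(X\times Y_0)\cup(X_0\times Y)$. Then some double solution in $X'\times Y'$ equals $K$ in $X'\times(Y'\cap Y_0)$.
\end{Lemma}

\begin{proof}
Let $\mathscr H$ be the Hilbert space of solutions in $L^2(X)$, and let $\iota:\mathscr H\to L^2(X_0)$ be restriction. For $j\ge0$, let $\pi_j$ be the spectral projection of $\iota^*\iota$ for $(e^{-2j-2},e^{-2j}]$. Define, column by column,
\[
K_j(\cdot,y)=(\iota^*\iota)^{-1}\pi_j\,\iota^*\big(K(\cdot,y)|_{X_0}\big),\qquad y\in Y.
\]
This is a double solution, and $\|K_j\|_{X\times Y}\le Ce^j$. For $y\in Y_0$ it equals $\pi_jK(\cdot,y)$, so $\|K_j\|_{X\times Y_0}\le C$.

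Expand $K_j$ in an orthonormal basis of $\mathscr H$ and apply (\ref{holder}) in $y$ to each coefficient. H\"older's inequality gives $\|K_j\|_{X\times Y'}\le Ce^{j(1-\beta)}$. On the range of $\pi_j$ we have $\|u\|_{X'}\le Ce^{-j\alpha}\|u\|_X$. Hence
\[
\|K_j\|_{X'\times Y'}\le Ce^{-j(\alpha+\beta-1)},
\]
and $\sum K_j$ converges to a double solution in $X'\times Y'$. It equals $K$ for $y\in Y_0$, since elements of $\ker\iota$ vanish in $X'$.
\end{proof}

In the next two lemmas $g=e^{2L}|dx|^2$, where $L\in C^\infty(\R^3)$ is bounded below and has positive definite Hessian. This metric is complete. Its curvature on the plane spanned by Euclidean orthonormal vectors $v,w$ is
\[
e^{-2L}\big(-L''(v,v)-L''(w,w)+(v\cdot\nabla L)^2+(w\cdot\nabla L)^2-|\nabla L|^2\big)<0 .
\]
By the Cartan--Hadamard theorem, the distance $\rho(x,y)=d_g(x,y)$ is smooth for $x\ne y$, and both partial gradients are nonzero there.

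\begin{Lemma}\label{levi}
Let $z_0=(x_0,y_0)$ and $\rho_0=\rho(z_0)>0$. A double solution defined in $\{\rho>\rho_0\}$ near $z_0$ extends to a neighbourhood of $z_0$.
\end{Lemma}

\begin{proof}
Take $g$-normal coordinates $x=(t,\xi)\in\R\times\R^2$ at $x_0$ and $y=(t',\xi')$ at $y_0$, with first axes along the partial gradients of $\rho$. The second variation formula gives
\[
\rho=\rho_0+t+t'+q(\xi,\xi')+O(|x|^3+|y|^3),
\]
where the quadratic form $q$ is positive definite because the curvature is negative. Put $F(t,\xi)=t+\kappa(2|\xi|^2-t^2)$ with $\kappa>0$ small. Near the origin, $F$ satisfies (\ref{weight}) in either chart, and
\begin{equation}\label{support}
\rho-\rho_0\ge F(x)+F(y)+\tfrac\kappa2(|x|^2+|y|^2).
\end{equation}
Choose successively $\delta$ small, $s\ll\kappa\delta^2$ and $\eta\ll\kappa s^2$. Set
\begin{align*}
X&=\{|x|<\delta,\ -s-\eta<F<s\},\\
X_0&=\{x\in X:\ F>s-\eta\ \text{ or }\ |x|>\delta/3\},\\
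X'&=\{|x|<\delta/2,\ -\eta/8<F<s-\eta/2\},
\end{align*}
and define $Y,Y_0,Y'$ in the same way. Apply Lemma~\ref{exponent} with $\chi=1$ near $\{|x|\le\delta/2,\ -s-\eta/2\le F\le s-\eta/2\}$. Both triples have exponent
\[
\frac{s+3\eta/8}{2s+\eta/2}>\frac12 .
\]

Let $x\in\overline X$ and $y\in\overline{Y_0}$. Either $F(x)+F(y)\ge-2\eta$ and $|y|\ge s/2$, or $F(x)+F(y)\ge-4s$ and $|y|\ge\delta/3$. In both cases $\rho>\rho_0$ by (\ref{support}). The same holds on $\overline{X_0}\times\overline Y$.

Lemma~\ref{cross} now gives a double solution in the neighbourhood $X'\times Y'$ of $z_0$. The path $x=0$, $y=(t',0)$, $t'>0$, reaches $X'\times(Y'\cap Y_0)$ within $(X'\times Y')\cap\{\rho>\rho_0\}$. By unique continuation along it, the new solution agrees with the given one on the side $\rho>\rho_0$ near $z_0$.
\end{proof}

\begin{Lemma}\label{hartogs}
Let $P,P'$ be defined in $B_2$. Put $\mathcal B=B_1\times B_1$ and $\mathcal B_c=\overline{\mathcal B}\cap\{\rho\ge c\}$. If $a>0$ and $K$ is a double solution near $\partial\mathcal B\cap\mathcal B_a$, then some double solution near $\mathcal B_a$ agrees with $K$ near $\partial\mathcal B\cap\mathcal B_a$.
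\end{Lemma}

\begin{proof}
For $c\ge a$, call a section over $\mathcal B_c$ of the sheaf of double solutions \emph{good} if its germs on $\partial\mathcal B$ are those of $K$. A section over a compact set is represented by one solution near that set, so we need a good section over $\mathcal B_a$.

Good sections are unique. Indeed, the set where two of them differ is open and closed in $\mathcal B_c$ by unique continuation, and it misses $\partial\mathcal B$. A maximum point of $\rho$ on it would be a critical point of $\rho$.

Let $c_*$ be the infimum of those $c\ge a$ for which a good section exists; note that $\mathcal B_c=\emptyset$ for large $c$. By uniqueness, we have a section over $\overline{\mathcal B}\cap\{\rho>c_*\}$. We claim that near each $z_0=(x_0,y_0)\in\overline{\mathcal B}$ with $\rho(z_0)=c_*$ it is represented by a double solution defined around $z_0$. For $z_0\in\mathcal B$ this is Lemma~\ref{levi}. Suppose instead that, say, $|x_0|=1$. Since $\nabla_y\rho\ne0$, there is a vector $v=(x_0,v')$ with $d\rho(z_0)v>0$. From any point of $\overline{\mathcal B}$ near $z_0$, a short segment in direction $v$ reaches $\partial\mathcal B$, and $\rho$ increases along it. By unique continuation on these segments, $K$ represents the section.

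These representatives are compatible, again by unique continuation, and they give a good section over $\mathcal B_{c_*}$. If $c_*>a$, compactness extends it to a good section over some $\mathcal B_c$ with $c<c_*$. Hence $c_*=a$.
\end{proof}

Let $U$ be an open ball and $z_*\in\partial U$. Inversions and similarities preserve systems of Laplace type, up to a nonzero scalar factor. After inverting in $\partial U$ and rescaling, any question local at $z_*$ can therefore be posed in $B_2$, with
\begin{equation}\label{normal}
z_*=0,\qquad U=B_2\setminus S,\qquad S=\{x:\ x_3\ge\sigma|x|^2\},\quad 0<\sigma<1.
\end{equation}

\begin{Theorem}\label{continuation}
Let $V$ be a neighbourhood of $z_*$, and let $K$ be a double solution in
\[
\{(x,y)\in V\times V:\ x\ne y,\ \text{and } x\in U\text{ or }y\in U\}.
\]
Then, for some neighbourhood $W$ of $z_*$, there is a double solution in $\{(x,y)\in W\times W:x\ne y\}$ that agrees with $K$ wherever both are defined.
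\end{Theorem}

\begin{proof}
We assume (\ref{normal}) and $V=B_2$. We first continue $K$ to pairs with $|x|$ near $1$ and $y$ near $0$. Let
\[
X=\{\tfrac12<|x|<\tfrac32\},\qquad X'=\{\tfrac34<|x|<\tfrac54\},
\]
and let $X_0\Subset U\cap X'$ be a ball. This triple has some exponent $\alpha>0$.

In $Y=B_{1/4}$ use the Carleman weight $F=-y_3+\sigma|y|^2/2$, which is at most $-\sigma|y|^2/2$ on $S$. Take $\chi=\chi_1(y)\chi_2(F(y))$, where $\chi_1\in C_c^\infty(Y)$ equals $1$ near $\overline{B_{1/8}}$, and $\chi_2$ equals $1$ on $(-\infty,2\delta]$ and $0$ on $[3\delta,\infty)$. With $b=\sigma/256$, the set $\supp\nabla\chi\cap\{F\ge-b\}$ lies in an open set $Y_0\Subset U\cap Y$, which we take to meet $B_\delta$. By Lemma~\ref{exponent}, $(Y_0,B_\delta,Y)$ has exponent $(b-2\delta)/(b+3\delta)$. Fix $\delta$ so small that this exceeds $1-\alpha$.

Lemma~\ref{cross} gives a double solution in $X'\times B_\delta$. By unique continuation in $y$, it agrees with $K$ when $y\in U$, and then also when $x\in U$. Interchanging the variables, we also continue $K$ to $B_\delta\times X'$.

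Now put $h=\sigma\delta^2$ and use the metric given by
\[
L=|x|^2+\lambda(h-x_3),\qquad\lambda>0.
\]
If $(x,y)\in\partial\mathcal B$, $x\ne y$, and $K$ is not yet defined there, then $x,y\in S\setminus B_\delta$. On the segment joining them we have $x_3\ge h$ and $L\le1$, so $\rho(x,y)\le2e<6$. Thus Lemma~\ref{hartogs} applies with $a=6$ and gives a double solution $K_\lambda$.

Let $0<\eta<h/4$. If $y\in B_{h/4}$ and $|x-y|>\eta$, then $\rho(x,y)\ge\eta e^{\lambda h/2}$. So for large $\lambda$, the function $K_\lambda$ is defined at all such pairs with $x\in B_1$. It equals $K$ near $|x|=1$. By unique continuation in $x$, it is independent of $\lambda$ and equals $K$ when $y\in U$. Let $\eta\to0$ and take $W=B_{h/4}$. Agreement for $x\in U$ follows by unique continuation in $y\in W\setminus\{x\}$.
\end{proof}

\section{Transfers of Solutions}

Theorem~\ref{continuation} gives no bound near the diagonal, so the kernel might act on solutions as an operator of infinite order. This section excludes that possibility.

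The \emph{free $n$-jet} of $u$ consists of its derivatives of order at most $n$ that contain $\partial_3$ at most once. If $Pu=0$, the free $n$-jet at a point determines the whole $n$-jet there.

\begin{Lemma}\label{jets}
Every free $n$-jet at $y$ is attained by a solution of $Pu=0$ near $y$. In particular, if $\zeta\in\mathbb C^3$, $\zeta\cdot\zeta=0$, and $v$ is a constant vector, there is a solution
\begin{equation}\label{test}
u(x)=v\,(\zeta\cdot(x-y))^n+O(|x-y|^{n+1}).
\end{equation}
\end{Lemma}

\begin{proof}
Rescale $B_r(y)$ to $B_1$ and solve the Dirichlet problem with harmonic polynomials of degree at most $n$ as data. As $r\to0$, the solutions converge smoothly to these polynomials. The map from the data to the free jet at the centre is bijective in the limit, hence also for small $r$. For (\ref{test}), prescribe the free jet of the displayed harmonic polynomial. Then $u$ vanishes to order $n$, and its Taylor term of degree $n$ is harmonic, so it is that polynomial.
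\end{proof}

\begin{Definition}
A transfer from $P$ to $P'$ over $W$ is a family of linear maps $T$, compatible with restriction, from solutions of $P$ to solutions of $P'$ on the open subsets of $W$. We require that, for every $y_0\in W$ and every neighbourhood $O\subset W$ of $y_0$, there be a smooth kernel, with $x$-support in a compact subset of $O$, that represents $Tu(y)$ for $y$ near $y_0$ and all solutions $u$ in $O$.
\end{Definition}

\begin{Theorem}\label{finite}
Let $U$ be an open ball and let $T$ be a transfer over a neighbourhood $W$ of $z_*\in\partial U$. Suppose that on $U\cap W$ it is given by a differential operator with coefficients in $C^\infty(W)$. Then, near $z_*$, it is given by a differential operator of finite order with smooth coefficients.
\end{Theorem}

We shall represent $Tu(y)$ by a density on a sphere about $y$ of variable radius $r(y)$, and estimate this density.

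Let $\mathscr H_\ell$ be the space of homogeneous harmonic polynomials of degree $\ell$. Give $\mathscr F=H^{1/2}(\mathbb S^2)$ the Hilbert norm $|f|^2=\sum(2\ell+1)\|f_\ell\|^2_{\mathbb S^2}$. For $f\in\mathscr H_\ell$ put
\[
Nf=(\ell+1)f,\qquad Z_jf=(2\ell+1)x_jf-|x|^2\partial_{x_j}f\in\mathscr H_{\ell+1},
\]
and let $\Theta_{ij}=x_i\partial_{x_j}-x_j\partial_{x_i}$. Multiplication by $x_j$ is symmetric in $L^2(\mathbb S^2)$, and this gives $Z_j^*=\partial_{x_j}$ in $\mathscr F$. Hence $\sum Z_j^2=0$. Direct calculation on $\mathscr H_\ell$ gives
\begin{equation}\label{algebra}
\begin{gathered}
{}[N,Z_j]=Z_j,\qquad [Z_i^*,Z_j]=(2\ell+1)\delta_{ij}-2\Theta_{ij},\\
\textstyle\sum Z_j^*Z_j=(\ell+1)(2\ell+3).
\end{gathered}
\end{equation}

Below, $\partial_j$ and $\nabla$ act in $y$, and $\|\cdot\|$ is the norm of $L^2(dy;\mathscr F)$. We consider radii $r(y)=e^{-L(y)}$ such that
\begin{equation}\label{radius}
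L''\ge c_0I,\qquad r\le r_0,\qquad |\partial^\gamma L|\le r^{-1/20}\quad(1\le|\gamma|\le4).
\end{equation}
Writing $L_j=\partial_jL$, set
\[
a_j=\partial_j-L_jN,\qquad \mathcal X=2\sum Z_ja_j+r\sum a_j^2 .
\]
The following estimate is proved at the end of the section.

\begin{Lemma}\label{estimate}
If (\ref{radius}) holds with $c_0\ge1$ and $r_0$ smaller than an absolute constant, then every smooth compactly supported $u(y)$ with values in $C^\infty(\mathbb S^2)$ satisfies
\[
\|\mathcal Xu\|^2\ge\tfrac12\|r^{1/4}\nabla u\|^2+c_0\|Nu\|^2 .
\]
\end{Lemma}

\begin{proof}[Proof of Theorem~\ref{finite}]
Assume (\ref{normal}) and $\overline{B_{4\delta}}\subset W$. We work with $y\in B_{2\delta}$ and with radii satisfying (\ref{radius}), where $r_0<\delta$ is small.

\smallskip\noindent\emph{The equation for the density.}
The substitution $x\mapsto y+r(y)x$ turns $P$ into a system on $B_1$ whose lower order coefficients are $O(r)$ in every $C^m$ norm. Their $y$-derivatives are $O(r(1+|\nabla L|))$. The Dirichlet problem is thus uniquely solvable. Write its Dirichlet-to-Neumann map as $N-1+R_y$. Then
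\begin{equation}\label{dn}
\|R_y\|_{H^{\pm1/2}\to H^{\pm1/2}}\le Cr,\qquad
\|\nabla R_y\|_{H^{1/2}\to H^{1/2}}\le Cr(1+|\nabla L|).
\end{equation}
The bounds on $H^{1/2}$ follow from the $H^2$ estimate for the difference between the solution and the harmonic extension. The bound on $H^{-1/2}$ follows by duality: by Green's formula, the transpose of the Dirichlet-to-Neumann map is that of the transposed system plus multiplication by a smooth matrix of size $O(r)$.

For a solution $u$ in $B_{r(y)}(y)$, let $f(y)$ be the boundary value of $x\mapsto r(y)u(y+r(y)x)$. There is a unique matrix $w(y)$ with entries in $\mathscr F$ such that
\begin{equation}\label{density}
Tu(y)=(w(y),f(y)),
\end{equation}
where $(\cdot,\cdot)$ is the bilinear form associated with the scalar product of $\mathscr F$. Since $T$ has smooth kernels supported inside the ball, elliptic regularity for the transposed Dirichlet problem shows that $w$ is jointly smooth in $y$ and the point of $\mathbb S^2$.

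If $u$ is a solution near the closed ball, the chain rule gives
\[
\partial_jf=(r^{-1}Z_j^*-L_jN+\Xi_j)f,\qquad \Xi_j=(r^{-1}x_j-L_j)R_y .
\]
Therefore $\partial_j(w,f)=(\nabla_jw,f)$, where $\nabla_j=a_j+r^{-1}Z_j+\Xi_j^t$ and the transpose refers to $(\cdot,\cdot)$. Such boundary values $f(y)$ are dense, as one sees by solving on slightly larger balls. So $P'Tu=0$ implies
\[
\Big(\sum\nabla_j^2+\sum A_j'\nabla_j+Q'\Big)w=0 .
\]
By (\ref{algebra}), $a_j$ commutes with $r^{-1}Z_j$, so $r\sum(a_j+r^{-1}Z_j)^2=\mathcal X$. By (\ref{radius}) and (\ref{dn}), the operators $\Xi_j^t$, $N\Xi_j^tN^{-1}$ and $r\nabla\Xi_j^t$ are uniformly bounded on $\mathscr F$. Consequently
\begin{equation}\label{weq}
(\mathcal X+\mathcal R)w=0,\qquad |\mathcal Rv|\le C_1(r|\nabla v|+|Nv|).
\end{equation}
Here $\mathcal R$ is a differential operator of first order in $y$, and $C_1$ is independent of $L$ and $c_0$. Fix $c_0=4C_1^2+2$. For small $r_0$, Lemma~\ref{estimate} gives
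\begin{equation}\label{apriori}
\|Nv\|\le\|(\mathcal X+\mathcal R)v\|
\end{equation}
for all smooth $v$ compactly supported in $B_{2\delta}$.

\smallskip\noindent\emph{The choice of radii.}
Let $\phi$ be smooth and convex, with $\phi(t)=0$ for $t\le0$ and $\phi(t)=t-\frac12$ for $t\ge1$. Put
\[
\theta_n(t)=\sum_{j=0}^n2^j\phi\big(2^j(t-t_j)\big),\qquad t_j=2-2^{1-j}.
\]
Then $\theta_n$ is convex, vanishes for $t\le0$, is at least $4^n$ for $t\ge3$, and is $O(4^n)$ on bounded sets. If $J\ge1$ is the largest index $j\le n$ with $t_j\le t$, then $\theta_n(t)\ge2^{J-2}$ and $|\theta_n^{(i)}(t)|\le C2^{5J}$ for $1\le i\le4$. Hence $|\theta_n^{(i)}|\le C(1+\theta_n)^5$, uniformly in $n$.

With $s=\sigma\delta^2$, define $r_n=e^{-L^{(n)}}$, $n\ge1$, by
\[
L^{(n)}(y)=C_0+c_0|y|^2+\theta_n(4-8y_3/s).
\]
For one large $C_0$, all these radii satisfy (\ref{radius}). They are independent of $n$ where $y_3>s/2$. Moreover, $r_n\ge e^{-C4^n}$ everywhere, and $r_n\le e^{-4^n}$ in $B_{s/8}$. Let $w_n$ be the corresponding densities.

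\smallskip\noindent\emph{The polynomial bound.}
Take $\chi\in C_c^\infty(B_{2\delta})$ equal to $1$ in $B_\delta$. By (\ref{weq}) and (\ref{apriori}),
\[
\|\chi w_n\|^2\le C\int_{\supp\nabla\chi}\big(|Nw_n|^2+|\nabla w_n|^2\big)\,dy .
\]
On $S\cap\supp\nabla\chi$ we have $y_3\ge s$, so the integrand is independent of $n$. At the remaining points, which lie in $U$, the functional (\ref{density}) is a fixed combination of derivatives of $u$ at the centre of the ball. Interior estimates for the rescaled Dirichlet problem and for its $y$-derivative bound the integrand there by $Cr_n^{-C}$. Thus $\|\chi w_n\|\le e^{C4^n}$.

It follows that, for some integer $m$,
\[
\sum_n\int_{B_{s/8}}r_n^{2m}|w_n|^2\,dy<\infty .
\]
So $r_n(y)^m|w_n(y)|$ is bounded in $n$ for almost every $y\in B_{s/8}$. At such a point, letting $n\to\infty$ in (\ref{density}) shows that $Tu(y)=0$ whenever the $m$-jet of $u$ vanishes at $y$.

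By Lemma~\ref{jets}, there are solutions $u_1,\dots,u_q$ whose free $m$-jets form a basis at every point near $0$. The coordinates $c_i(y)$ of the free jet of a solution $u$ in this basis are smooth differential expressions in $u$. We obtain $Tu(y)=\sum c_i(y)Tu_i(y)$ almost everywhere, and then everywhere by continuity.
\end{proof}

The next lemma will lower the order. We form symbols by replacing $\partial$ with $\zeta$, and we call $\{\zeta\in\mathbb C^3:\zeta\cdot\zeta=0\}$ the \emph{null cone}.

\begin{Lemma}\label{symbol}
Let $R$ be a differential operator of order at most $n$, with smooth coefficients near $z_*\in\partial U$, that maps local solutions of $P$ to solutions of $P'$. Suppose that in $U$ it acts on solutions as an operator of order less than $n$. Then its symbol $R_n(y,\zeta)$ of order $n$ vanishes on the null cone for all $y$ near $z_*$.
\end{Lemma}

\begin{proof}
By (\ref{test}), an operator that annihilates all local solutions of $P$ has principal symbol zero on the null cone. This gives the assertion for $y\in U$. It also applies to $P'R-RP$, which has order at most $n+1$, and yields
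\[
2\zeta\cdot\nabla_yR_n+(A'\cdot\zeta)R_n-R_n(A\cdot\zeta)=0\qquad(\zeta\cdot\zeta=0).
\]
Let $\zeta=\xi+\ii\xi'$ with $\xi,\xi'$ orthonormal. On each plane parallel to $\xi$ and $\xi'$ this is a linear $\bar\partial$-system with smooth coefficients, so it has unique continuation. If $\xi$ is close to the inner normal of $U$ at $z_*$, and $y$ is close to $z_*$, the plane through $y$ meets $U$ near $z_*$. Hence $R_n(y,\zeta)=0$. By homogeneity this holds on a nonempty open part of the irreducible null cone, and so on all of it.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{estimate}]
Put $b_j=-a_j^*=\partial_j+L_jN$ and
\[
\mathcal C=\sum Z_ja_j,\quad \widetilde{\mathcal C}=\sum Z_j^*b_j,\quad
\mathcal A=r\sum a_j^2,\quad \widetilde{\mathcal A}=r\sum b_j^2 .
\]
Subtracting $\|(2\widetilde{\mathcal C}-\widetilde{\mathcal A})u\|^2$ from $\|(2\mathcal C+\mathcal A)u\|^2$, we get
\begin{equation}\label{split}
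\begin{split}
\|\mathcal Xu\|^2\ge{}&4\big(\|\mathcal Cu\|^2-\|\widetilde{\mathcal C}u\|^2\big)
+4\operatorname{Re}\big\langle(\mathcal A^*\mathcal C+\widetilde{\mathcal C}^*\widetilde{\mathcal A})u,u\big\rangle\\
&+\big\langle(\mathcal A^*\mathcal A-\widetilde{\mathcal A}^*\widetilde{\mathcal A})u,u\big\rangle .
\end{split}
\end{equation}

The first term is a sum over degrees, so to estimate it we let $u$ take values in $\mathscr H_\ell$. There $a_i^*a_j=b_j^*b_i+2(\ell+1)L_{ij}$. Together with (\ref{algebra}), this gives
\begin{equation}\label{identity}
\|\mathcal Cu\|^2-\|\widetilde{\mathcal C}u\|^2
=\int q(b_1u,b_2u,b_3u)+2(\ell+1)\int\sum L_{ij}\langle Z_ju,Z_iu\rangle ,
\end{equation}
where
\[
q(v)=(2\ell+1)|v|^2+2\sum\langle\Theta_{ij}v_j,v_i\rangle,\qquad v\in\mathscr H_\ell^3 .
\]
The last term of (\ref{identity}) is at least $4c_0\|N^{3/2}u\|^2$.

The form $q$ is nonnegative. To see this, use the Fischer product, in which $x_i$ and $\partial_{x_i}$ are adjoint. On $\mathscr H_\ell$ it is a multiple of our scalar product, and in it
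\[
\sum\langle\Theta_{ij}v_j,v_i\rangle
=\Big|\sum\partial_{x_j}v_j\Big|^2-\sum\langle\partial_{x_i}v_j,\partial_{x_j}v_i\rangle
\ge-\sum|\partial_{x_i}v_j|^2=-\ell|v|^2 .
\]
Also $q(v)\le C(\ell+1)|v|^2$. Since $r\le1$, we have pointwise
\[
q(bu)\ge r^{1/2}q(bu)\ge\tfrac12r^{1/2}q(\nabla u)-Cr^{1/2}|\nabla L|^2|N^{3/2}u|^2 .
\]
As $\Theta_{ij}=-\Theta_{ji}$, integration by parts gives
\[
\int r^{1/2}q(\nabla u)=(2\ell+1)\int r^{1/2}|\nabla u|^2+\int r^{1/2}\sum L_i\langle\Theta_{ij}\partial_ju,u\rangle .
\]
Now use the Cauchy--Schwarz inequality and $r^{1/2}|\nabla L|^2\le3r_0^{2/5}$, and sum over $\ell$. For small $r_0$ and general $u$, we find
\begin{equation}\label{gain}
\|\mathcal Cu\|^2-\|\widetilde{\mathcal C}u\|^2\ge\tfrac14\|r^{1/4}N^{1/2}\nabla u\|^2+3c_0\|N^{3/2}u\|^2 .
\end{equation}

The other two operators in (\ref{split}) are
\[
\sum_{i,j}\big(b_i^2\,rZ_ja_j-a_jZ_j\,r\,b_i^2\big),\qquad
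\sum_{i,j}\big(b_i^2r^2a_j^2-a_j^2r^2b_i^2\big).
\]
Expand them by Leibniz' rule and $NZ_j=Z_j(N+1)$. In each, the terms of highest total degree in $(N,\partial)$ cancel. In the second, the terms without $N$ cancel as well. Both are therefore finite sums of terms
\[
\varphi(y)\,YN^m\partial^\gamma,\qquad Y\in\{Z_1,Z_2,Z_3,N\},\quad m+|\gamma|\le2 .
\]
Here $\varphi$ is a constant times $r$ or $r^2$ times a product of derivatives of $L$ whose orders add up to at most $4-|\gamma|$. By (\ref{radius}), $|\varphi|\le Cr^{4/5}$, and $|\nabla\varphi|\le Cr^{4/5}$ if $|\gamma|=2$.

Integrate by parts once when $|\gamma|=2$. The operator $Y$ changes the degree by at most one and has norm $O(\ell+1)$ on $\mathscr H_\ell$. So the last two terms of (\ref{split}) are bounded in absolute value by
\[
C\int r^{4/5}\big(|N^{1/2}\nabla u|^2+|N^{3/2}u|^2\big).
\]
For small $r_0$ this is absorbed by (\ref{gain}).
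\end{proof}

\section{Proof of Theorems~\ref{main}--\ref{local}}

Steps I--III prove Theorem~\ref{local} at a point $z_*\in\partial U\cap V$. Step IV makes it global, and Step V connects it with the measurements.

\medskip\noindent\textbf{Step I: Reduction to systems of Laplace type}\medskip

Define
\[
P^eu=-\mu Mu+\eps\mu\nabla\big(\eps^{-2}\mu^{-1}\dv(\eps u)\big),
\]
and define $P^h$ by interchanging $\eps$ and $\mu$, also in $M$. Both are of Laplace type. A solution of (\ref{maxwell}) has $\dv(\eps\bE)=\dv(\mu\bH)=0$, so $P^e\bE=0$ and $P^h\bH=0$.

Conversely, if $P^eu=0$ and $P^hv=0$, then
\begin{align*}
\Pi^eu&=\Big(u+k^{-2}\nabla\big(\eps^{-2}\mu^{-1}\dv(\eps u)\big),\ (\ii k\mu)^{-1}\curl u\Big),\\
\Pi^hv&=\Big(-(\ii k\eps)^{-1}\curl v,\ v+k^{-2}\nabla\big(\mu^{-2}\eps^{-1}\dv(\mu v)\big)\Big)
\end{align*}
solve (\ref{maxwell}). For example, the first component $\bE$ of $\Pi^eu$ satisfies $\curl\bE=\curl u$ and $k^2\eps\bE=\curl\mu^{-1}\curl u$. Moreover, $\Pi^e\bE=(\bE,\bH)$ for every solution of (\ref{maxwell}). The principal symbols of $\Pi^e$ and $\Pi^h$ are
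\begin{equation}\label{pisymbol}
u\mapsto\frac{\zeta\cdot u}{k^2\eps\mu}\,(\zeta,0),\qquad v\mapsto\frac{\zeta\cdot v}{k^2\eps\mu}\,(0,\zeta).
\end{equation}
Apply these operators to the solutions (\ref{test}). For every null $\zeta$ and every $n\ge0$, we obtain Maxwell fields near $y$ with leading Taylor terms
\begin{equation}\label{mjets}
(\zeta\cdot(x-y))^n(\zeta,0)\qquad\text{and}\qquad(\zeta\cdot(x-y))^n(0,\zeta).
\end{equation}
Null vectors span $\mathbb C^3$, so local Maxwell fields take all values in $\mathbb C^6$ at $y$.

\medskip\noindent\textbf{Step II: Construction of the transfer}\medskip

Subscripts $1,2$ refer to the two media. For $x\ne y$, put
\[
K(x,y)=\begin{cases}\mathbb G_1(x,y),&y\in U,\\ \mathbb G_2(x,y),&x\in U.\end{cases}
\]
By hypothesis this is consistent. The columns of $K$ are annihilated by $M_1$ in $x$, and its rows by $M_2$ in $y$. So $K$ is a double solution for $P_1^e,P_2^e$. By Theorem~\ref{continuation}, it extends to all distinct $x,y$ in a ball $W$ about $z_*$.

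The extension still satisfies both Maxwell equations. Indeed, for fixed $x$, the rows of $M_1^xK$ solve $P_2^e$ in $W\setminus\{x\}$ and vanish in $U$, hence everywhere. The argument for $M_2^y$ is the same.

If $M_1\bE=0$ in an open subset of $W$, define
\[
\bE'(y)=\int K(x,y)^TM_1(\chi\bE)(x)\,dx ,
\]
where the cutoff $\chi$ is supported in that subset and equals $1$ near $y$. The integrand vanishes near $x=y$. Since $M_1$ is formally symmetric, the integral does not depend on $\chi$. We have $M_2\bE'=0$, and $\bE'=\bE$ in $U$. Hence
\[
\mathbf T(\bE,\bH)=\big(\bE',(\ii k\mu_2)^{-1}\curl\bE'\big)
\]
maps Maxwell fields of the first medium to those of the second, and it is the identity in $U$.

Integration by parts shows that $\mathbf T\Pi_1^e$ is a transfer from $P_1^e$ to $P_2^e\oplus P_2^h$. In $U$ it equals $\Pi_1^e$. By Theorem~\ref{finite}, it is given by a differential operator near $z_*$. Since $\Pi^e_1\bE=(\bE,\bH)$, the same is true of $\mathbf T$.

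\medskip\noindent\textbf{Step III: The transfer is the identity}\medskip

Suppose that $\mathbf T$ is represented by an operator of order $n\ge1$, with principal symbol $t(y,\zeta)$. Apply Lemma~\ref{symbol} to $\mathbf T\Pi_1^e$ and $\mathbf T\Pi_1^h$, which have order at most $n+2$ and act in $U$ as operators of order $2$. By (\ref{pisymbol}), near $z_*$,
\[
t(y,\zeta)(\zeta,0)=t(y,\zeta)(0,\zeta)=0\qquad(\zeta\cdot\zeta=0).
\]

Let $c(\zeta)$ be a row of one of the four $3\times3$ blocks of $t$. Then $c\cdot\zeta=\alpha(\zeta)\,\zeta\cdot\zeta$ for a polynomial $\alpha$. Since $(c-\alpha\zeta)\cdot\zeta=0$, exactness of the Koszul complex gives $c=\alpha\zeta+\beta\times\zeta$. The polynomials $\alpha,\beta$ have degree $n-1$. They can be chosen linearly in $c$, hence smoothly in $y$. Thus
\[
c(\partial)\cdot\bE=\alpha(\partial)\dv\bE+\beta(\partial)\cdot\curl\bE,
\]
and likewise for $\bH$. On Maxwell fields, the divergences and curls are expressions of order zero. So $\mathbf T$ is represented by an operator of order $n-1$. After finitely many repetitions, $\mathbf T$ is multiplication by a smooth $6\times6$ matrix in a ball about $z_*$.

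Apply this matrix to the fields (\ref{mjets}) with $n=1$. The images are Maxwell fields that vanish at $y$, so their curls vanish at $y$. Each $3\times3$ block $A$ therefore satisfies $\zeta\times A\zeta=0$ for all null $\zeta$. The null cone is not contained in a finite union of proper subspaces, so $A$ is scalar. We can thus write
\[
\mathbf T(\bE,\bH)=(t_{11}\bE+t_{12}\bH,\ t_{21}\bE+t_{22}\bH)
\]
with scalar functions $t_{ij}$. The first equation in (\ref{maxwell}) for the image reads
\[
\nabla t_{11}\times\bE+\nabla t_{12}\times\bH+\ii k(t_{11}\mu_1\bH-t_{12}\eps_1\bE)=\ii k\mu_2(t_{21}\bE+t_{22}\bH).
\]
The values of $\bE$ and $\bH$ at a point are arbitrary. Taking the antisymmetric parts of their coefficient matrices gives $\nabla t_{11}=\nabla t_{12}=0$. The second equation gives $\nabla t_{21}=\nabla t_{22}=0$. The matrix is the identity in $U$, hence in the whole ball. The two equations now say that $\mu_1=\mu_2$ and $\eps_1=\eps_2$. This proves Theorem~\ref{local}.

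\medskip\noindent\textbf{Step IV: Determination of the medium and the boundary}\medskip

Let $\bG_1,\bG_2$ be connected Lipschitz domains with smooth nowhere vanishing coefficients. Assume that the problem $M_j\bE=J$, $J\in C_c^\infty(\bG_j)^3$, is well posed with (\ref{pec}) and, in the unbounded case, the radiation condition. By reciprocity, the kernel $\mathbb G_j$ of its solution operator is a Green tensor. Suppose that the coefficients agree in a ball $O\subset\bG_1\cap\bG_2$ and that $\mathbb G_1=\mathbb G_2$ in $O\times O$. We claim that the domains and the coefficients coincide.

Consider the open set of points of $\bG_1\cap\bG_2$ near which the coefficients agree, and let $\mathscr U$ be its component containing $O$. The difference $\mathbb G_1-\mathbb G_2$ is a double solution in $\mathscr U\times\mathscr U$, so it vanishes there.

Suppose that $\partial\mathscr U$ has a point in $\bG_1\cap\bG_2$. Choose a point of $\mathscr U$ very close to it, and let $U$ be the largest ball about the chosen point contained in $\mathscr U$. Then $\partial U$ contains a point $z_*\in\partial\mathscr U\cap\bG_1\cap\bG_2$. Theorem~\ref{local} gives $z_*\in\mathscr U$, a contradiction. Hence $\partial\mathscr U\subset\partial\bG_1\cup\partial\bG_2$.

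Now suppose that $\mathscr U\ne\bG_1$. Since $\bG_1$ is connected, it contains a point of $\partial\mathscr U$, and this point lies on $\partial\bG_2$. In a small Lipschitz chart about it, $\bG_2$ is connected and so coincides with $\mathscr U$. For $J\in C_c^\infty(\mathscr U)^3$, the two solutions agree in $\mathscr U$. The first is smooth across this piece of $\partial\bG_2$, and the second has zero tangential trace on it. Using a countable dense family of currents $J$, we find a point $x\in\bG_1$ and a unit vector $\nu$ such that
\[
\nu\times\mathbb G_1(x,y)=0\qquad\text{for all }y\in\mathscr U .
\]
By unique continuation this holds for all $y\in\bG_1\setminus\{x\}$. Every solution of $M_1\bE=0$ near $x$ satisfies $\bE(x)=\int\mathbb G_1(x,y)M_1(\chi\bE)(y)\,dy$, with a cutoff $\chi$ equal to $1$ near $x$. Hence $\nu\times\bE(x)=0$, which contradicts the last statement of Step I. So $\mathscr U=\bG_1$, and by symmetry $\mathscr U=\bG_2$. This proves the claim.

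\medskip\noindent\textbf{Step V: From the measurements to the Green tensors}\medskip

\begin{proof}[Proof of Theorem~\ref{main}]
Let $B_R$ contain both obstacles and both inhomogeneities. By Rellich's lemma, the two total fields $\bE_j(\cdot\,;p,d)$ agree outside $\overline{B_R}$. Let $J$ be a smooth current compactly supported there, and let $\bE_j^J$ be the field it radiates. The mixed reciprocity relation, obtained from Green's formula, is
\[
4\pi\ii k\;p\cdot\bE^J_{j,\infty}(-d)=\int J(y)\cdot\bE_j(y;p,d)\,dy .
\]
So $\bE_1^J$ and $\bE_2^J$ have the same far-field pattern, and they agree outside $\overline{B_R}$. Thus $\mathbb G_1(x,y)=\mathbb G_2(x,y)$ for $|x|,|y|>R$, and Step IV applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{patch}]
We use the boundary determination theorem of Joshi and McDowall \cite{JM}: the full symbol of the admittance map near a smooth boundary point determines the Taylor series of the permittivity, conductivity and permeability there. By elliptic boundary regularity, this symbol depends only on the domain and the coefficients near that point. It is known on $\Gamma$ from the local map. So the two media agree to infinite order on $\Gamma$, and they admit a common smooth extension across it.

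Push a small part of $\Gamma$ outward by a diffeomorphism that is $C^1$-close to the identity. This adds the same region to both domains; call the enlarged domains $\widetilde\bG_j$. On $H_0(\curl;\bG_j)$, the Maxwell form defines an invertible operator by the Fredholm alternative. The pullback of the form on $\widetilde\bG_j$ is a small perturbation of it, so the enlarged problems are well posed.

Let $J$ be supported in the interior of the added region, and let $\bE_1^J$ be the solution in $\widetilde\bG_1$. Its tangential trace on $\partial\bG_1$ is compactly supported in $\Gamma$. Solve the second system in $\bG_2$ with this trace. The equality of the admittance maps extends by density to such traces, so the tangential magnetic fields agree on $\Gamma$. This solution and the restriction of $\bE_1^J$ to the added region therefore glue to $\bE_2^J$. Hence the Green tensors agree when both variables lie in the added region, and Step IV applies to $\widetilde\bG_1,\widetilde\bG_2$.
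\end{proof}

\section{Concluding Remarks}

Taking the second configuration in Theorem~\ref{main} to be free space shows that no medium satisfying (\ref{medium}) can hide a perfect conductor from all plane waves, even at one frequency. Nor can a coating make one conductor scatter like another.

Condition (\ref{pec}) entered Step IV only through well-posedness, reciprocity, and the existence of a nontrivial pointwise linear relation between $\bE$ and $\bH$ on the boundary. The same argument therefore determines the shape and the medium for magnetic, impedance or mixed boundary conditions of unknown type, whenever the forward problem is well posed and reciprocal.

Our results use all incident directions and polarizations. They do not address the formally determined problem of \cite{Liu}, in which only one wave is sent. The proof gives no stability estimate. It also uses smoothness and isotropy; the latter is what gives the systems in Step I a common scalar principal part.

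\end{document}
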